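# Almost Lipschitz recovery of a Lorentzian metric from local measurements of nonlinear waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kurylev, Lassas and Uhlmann showed that measurements of nonlinear waves near a timelike curve determine the conformal structure of the surrounding causal diamond. We prove that this determination is Hölder stable with every exponent θ < 1, together with that of all lower order coefficients. The result holds in every spacetime dimension d ≥ 3 and for every integer power nonlinearity. The metric may depend on time, the topology is unknown, and conjugate points are allowed. The estimate fails for θ = 1.

## 1. Introduction

On a globally hyperbolic spacetime $(M,g)$ consider
$$Pu+hu^m=f,\qquad P=\Box_g+X+V,\qquad \Box_g=-\operatorname{div}_g\nabla, \tag{1}$$
where $X$ is a vector field. An observer places small sources $f$ in a neighbourhood $U$ of a timelike curve and records $u|_U$.

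### Previous results

*Uniqueness.* Kurylev, Lassas and Uhlmann [KLU] proved that, for $\dim M=4$ and $m=2$, exact data determine the conformal class of $g$ in the observer's causal diamond. The conformal factor and the nonlinearity were studied in [LUW], and general dimensions in [FLO]. For a known metric, potentials and nonlinearities were recovered in [FO], [LLPoT] and [CLZ2].

*Stability with a known metric.* Lassas, Liimatainen, Potenciano-Machado and Tyni [LLPT] proved Hölder stability for $h$ from boundary data when $m\ge4$. Chen, Lu and Zhang [CLZ1] treated local data in Minkowski space with $m=3$. Their exponent is at most $1/45$ for $h$, and smaller for $V$. More recently, [BKV] treated time-independent lower order coefficients from boundary data. For the linear equation, [FiO] proved Lipschitz stability for a potential under a null-cone foliation assumption.

*Stability of the metric.* For linear equations with time-independent coefficients, Hölder estimates are known under simplicity or convex foliation assumptions [SU], [SUV]. In general geometry the estimate of [BKL] is of log-log type. To my knowledge, no stability estimate has been proved for the metric, or its conformal class, in the problem of [KLU]. We prove one here.

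### Setting

Fix integers $d\ge3$ and $m\ge2$, and a connected globally hyperbolic spacetime $(M,\hat g)$ of dimension $d$. A *system* is a pair $S=(P,h)$ as in (1), with smooth real coefficients, such that $h$ vanishes nowhere and every $g$-causal vector is $\hat g$-timelike.

The metric $\hat g$ only bounds the speed of propagation. Each such $g$ is globally hyperbolic, and every globally hyperbolic $g$ admits such a $\hat g$ [BM]. An *a priori class* is a set of systems that is compact for $C^\infty$ convergence on compact sets.

Let $\mathcal A$ and $\tilde{\mathcal A}$ be a priori classes on manifolds $M$ and $\tilde M$, which need not be diffeomorphic. Assume that the manifolds have an open set in common, and let $U$ be a relatively compact open subset of it. Let $\mu:[-1,1]\to U$ be a smooth curve that is future timelike for all metrics in both classes. Norms are taken with respect to fixed Riemannian metrics.

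Fix an integer $s>d$ and a sufficiently small $\varepsilon_0>0$. For real $f\in C_c^\infty(U)$ with $\|f\|_{C^s}\le\varepsilon_0$, let $\mathcal L_Sf=u|_U$, where $u$ is the forward solution of (1). Put
$$K=J_g^+(\mu(-1))\cap J_g^-(\mu(1)),$$
and define $\tilde K$ in the same way using $\tilde g$.

### Results

**Theorem 1.** *For every $\theta\in(0,1)$ and $k\in\mathbb N$ there are $C,\delta_0>0$ with the following property. Suppose that $S\in\mathcal A$, $\tilde S\in\tilde{\mathcal A}$, $0<\delta\le\delta_0$, and*
$$\sup_{\|f\|_{C^s}\le\varepsilon_0}\|\mathcal L_Sf-\mathcal L_{\tilde S}f\|_{L^2(U)}\le\delta. \tag{2}$$
*Then there are a diffeomorphism $\Phi$ from a neighbourhood of $K$ onto a neighbourhood of $\tilde K$, and smooth positive functions $\alpha,\beta$, such that*
$$\|\alpha^{-1}(\Phi^*\tilde P)\beta-P\|_{C^k(K)}+\|\alpha^{-1}\beta^m\,\Phi^*\tilde h-h\|_{C^k(K)}\le C\delta^\theta. \tag{3}$$
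*Near $\mu$ we have $\Phi=\mathrm{id}$ and $\alpha=\beta=1$. The $C^k(K)$ norms of $\log\alpha$ and $\log\beta$ are at most $C$. In particular,*
$$\|(\alpha/\beta)\,\Phi^*\tilde g-g\|_{C^k(K)}\le C\delta^\theta .$$

The norm of an operator here means the norm of its coefficients. The triple $(\Phi,\alpha,\beta)$ is the natural gauge of the problem: it changes coordinates, multiplies the equation by a function, and rescales the unknown.

**Corollary 2.** *In Theorem 1:*

*(a) If $X=\tilde X=0$, $h=\tilde h=1$ and $m\ne\frac{d+2}{d-2}$, then*
$$\|\Phi^*\tilde g-g\|_{C^k(K)}+\|\Phi^*\tilde V-V\|_{C^k(K)}\le C\delta^\theta.$$

*(b) If $M=\tilde M$ with the same subset $U$, and $g=\tilde g$, $X=\tilde X$, then*
$$\|\tilde V-V\|_{C^k(K)}+\|\tilde h-h\|_{C^k(K)}\le C\delta^\theta.$$

Part (a) covers $\Box_gu+u^2=f$ in dimension four. Part (b) raises the exponents of [CLZ1] to any $\theta<1$ and extends that result to curved spacetimes.

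**Proposition 3.** *Theorem 1 is false for $\theta=1$ and $k=2$, even for potentials on Minkowski space supported outside $U$.*

The constants $C$ and $\delta_0$ come from a compactness argument and are not explicit.

### Method

We start from the scheme of [CLZ1]: bound a multilinear response operator by the data, test it with oscillating waves, and read off coefficients from the leading and subleading symbols. We also use higher order linearization [KLU], three-wave interactions [CLOP], and a version of the three-to-one scattering relation [FLO]. The subleading amplitude was used in [FO], and three-wave interactions for quadratic equations in [UZ] and [LLPoT]. Compactness was used to prove stability in [AKKLT].

There are three new steps. First, we compare complete asymptotic expansions whose phases are different and unknown, with an arbitrarily small loss in the exponent. Second, we use the leading coefficient to locate the interaction point, which produces $\Phi$. Third, we separate the four ray integrals in the subleading coefficient algebraically. This avoids the small-angle limit of [CLZ1], which costs a power of $\delta$.

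## 2. Reduction to a multilinear estimate

If Theorem 1 fails for some $\theta,k$, then for each $\nu\in\mathbb N$ there is a counterexample with $C=\nu$ and $\delta_0=1/\nu$. By compactness we may assume that
$$S_\nu\to S,\qquad \tilde S_\nu\to\tilde S,\qquad \delta_\nu\to0,$$
with (2) holding for each $\nu$. It suffices to prove the conclusion along any such sequence, for large $\nu$, with a constant independent of $\nu$. From now on, objects without the index $\nu$ belong to the limit systems.

Write $a_\nu\approx b_\nu$ if $a_\nu-b_\nu=O(\delta_\nu^\theta)$ for **every** $\theta<1$. For points this refers to their distance. For smooth objects on an open set it refers to every $C^k$ norm on every compact subset. Such objects need only be defined on each compact subset for large $\nu$. We use two principles.

**(I)** A sequence that is bounded in $C^\infty_{\rm loc}$ and is $\approx0$ in $L^2_{\rm loc}$ is $\approx0$. This follows by interpolation.

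**(II)** To prove that $F_\nu\approx0$ locally uniformly, it suffices to prove $F_\nu(x_\nu)\approx0$ along every subsequence and for every convergent sequence $x_\nu$. All our arguments apply to subsequences.

Let $G$ be the retarded Green operator of $P$, and let $G^t$ be its transpose with respect to $dV_g$ (see [BGP]). We work in a time slab of $\hat g$ containing $\overline U$. All waves below are supported in a fixed compact part of this slab, so energy estimates are uniform in $\nu$.

Solve $u=G(\epsilon f-hu^m)$ by contraction in $C_tH^s_x$. For $\|f\|_{C^s}\le1$, the solution is holomorphic in $\epsilon$ and uniformly bounded on a fixed disc. Its coefficients of $\epsilon$ and $\epsilon^m$ are
$$Gf\qquad\text{and}\qquad -G(h(Gf)^m).$$
For $m=2$, the coefficient of $\epsilon^3$ is $2G\big(h\,Gf\,G(h(Gf)^2)\big)$. By (2) and interpolation in the real variable $\epsilon$, the Taylor coefficients for $S_\nu$ and $\tilde S_\nu$ are $\approx$ in $L^2(U)$, uniformly in $f$.

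Take $f=P_\nu w$ with $w\in C_c^\infty(U)$. Then $\tilde G_\nu f\approx G_\nu f=w$ on $U$ by (I). Applying $\tilde P_\nu$ gives $P_\nu w\approx\tilde P_\nu w$, so $P_\nu\approx\tilde P_\nu$ on $U$. Applying these operators to the coefficients of $\epsilon^m$ gives $h_\nu\approx\tilde h_\nu$ on $U$.

Choose $\chi\in C_c^\infty(U)$ equal to $1$ on a neighbourhood $U'$ of $\mu$, and replace $\tilde S_\nu$ by $\tilde S_\nu+\chi(S_\nu-\tilde S_\nu)$. For large $\nu$ this is a system, and the change is $\approx0$. After increasing $s$, the Taylor coefficients also change by $\approx0$ uniformly in $f$. This follows from $G'-G=G'(P-P')G$ and energy estimates. We may therefore assume that
$$S_\nu=\tilde S_\nu\quad\text{on }U'.$$

Put $n_0=n_1=n_2=1$ and $n_3=\max(1,m-2)$. For complex $f_j\in C_c^\infty(U')$, let $v_0=G^tf_0$ and $v_j=Gf_j$ for $j=1,2,3$. Define
$$Q=\int h\,v_0v_1v_2v_3^{n_3}\,dV_g\qquad(m\ge3),$$
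$$Q=\int hv_0\big[v_1G(hv_2v_3)+v_2G(hv_1v_3)+v_3G(hv_1v_2)\big]\,dV_g\qquad(m=2).$$
Polarization and complex multilinear extension give
$$|Q_\nu-\tilde Q_\nu|\le\epsilon_\nu\prod_{j=0}^3\|f_j\|_{C^s}^{n_j},\qquad 0<\epsilon_\nu\approx0. \tag{4}$$
In particular, $Q=\tilde Q$ for the limit systems.

## 3. Null segments and rays

We use standard facts on globally hyperbolic spacetimes [BEE]. The relation $\le$ is closed, causal diamonds are compact, and inextendible causal geodesics leave every compact set. The endpoints of a causal curve are chronologically related unless the curve is an unbroken null geodesic, up to parametrization.

Call a null geodesic segment *optimal* if its endpoints are not chronologically related. Call it *regular* if it is nontrivial and can be prolonged at one end to a longer optimal segment. Short nontrivial null segments are regular.

**(G1)** Null segments close to a regular segment are regular. This is the lower semicontinuity of the null cut function [BEE, Ch. 9]. In particular, a regular segment can be prolonged at both ends, and it contains no pair of conjugate points.

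**(G2)** A regular segment is the only causal curve joining any two of its points. Otherwise the ends of an optimal prolongation would be joined by a causal curve that is not an unbroken null geodesic.

**(G3)** Let a regular segment $\gamma$ have future endpoint $z$ on a future timelike curve $\zeta$. Then the arrival time $x\mapsto\min\{t:x\le\zeta(t)\}$ is smooth near $\gamma\setminus\{z\}$. Its gradient is nonzero, null, and tangent to $\gamma$ along $\gamma$. The time-reversed statement also holds.

Indeed, in the absence of conjugate points we can solve $\exp_xv=\zeta(t)$ smoothly for $v$. The implicit function theorem then solves $g(v,v)=0$ for $t$, and the first variation formula gives the gradient. The resulting segments are optimal by (G1).

**(G4)** If $x_\nu\le y_\nu$ for $g_\nu$, and $x_\nu\to x$, $y_\nu\to y$, then $x\le y$ for $g$. This is the limit curve theorem [Mi], applied in a compact diamond of $\hat g$.

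Prolong $\mu$ to a timelike curve $[-T,T]\to U'$ with $T>1$, and put
$$D=I_g^+(\mu(-T))\cap I_g^-(\mu(T)).$$
Define $\tilde D$ likewise. These sets are open, connected and causally convex.

In tubular coordinates with $\mu(t)=(t,0)$, let $\mu_a(t)=(t,(T^2-t^2)a)$. For $a$ in a small open ball these curves are timelike. For $|t|<T$ they foliate an open set $W\subset U'$ that is contained in both $D$ and $\tilde D$. For $x\in D$, set
$$t_a^+(x)=\min\{t:x\le\mu_a(t)\},\qquad t_a^-(x)=\max\{t:\mu_a(t)\le x\}.$$
These functions are continuous and take values in $(-T,T)$.

A *ray* $\omega$ is a null direction at a base point in $W$. It determines future and past half-geodesics $\gamma^\pm(\omega)$ in $M$ and $\tilde\gamma^\pm(\omega)$ in $\tilde M$. The ray is *incoming* at $x$ if $\gamma^+(\omega)$ reaches $x$ along an optimal, possibly trivial, segment. It is *outgoing* if $\gamma^-(\omega)$ does so. It is *regular* if that segment is regular. We use the same terms in $\tilde M$.

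Every $x\in D$ has an outgoing ray based at $\mu_a(t_a^+(x))$ and an incoming ray based at $\mu_a(t_a^-(x))$. By sliding the base point, every incoming or outgoing ray is a limit of regular ones. By (G1), the directions at $x$ of regular rays of either kind form a nonempty open set.

We also record a counting fact.

**(G5)** The rays lying on a single $\tilde g$-geodesic account for only countably many directions at $x$. Indeed, that geodesic meets $W$ in countably many arcs, and each arc lies on a single $g$-geodesic.

## 4. The interaction of four waves

Three distinct null directions at $x$ span a three-dimensional Lorentzian subspace. We call the set of null directions of such a subspace a *circle*. After omitting any one direction, a circle can be parametrized as $Z(\tau)=E_0+\tau E_1+\tau^2E_2$ in a suitable basis. For four distinct parameters, Lagrange interpolation gives
$$\xi_0+\xi_1+\xi_2+\xi_3=0,\qquad \xi_j=\frac{Z(\tau_j)}{\prod_{l\ne j}(\tau_j-\tau_l)}. \tag{5}$$

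A *configuration* at $x$ consists of a regular outgoing ray $\omega_0$ and regular incoming rays $\omega_1,\omega_2,\omega_3$ whose directions at $x$ are distinct and lie on a circle. Any regular $\omega_0,\omega_1,\omega_2$ with distinct directions can be completed to a configuration: choose the direction of $\omega_3$ on their circle, close to that of $\omega_1$.

Fix a configuration, with base points $z_j$ and segments $\gamma_j$.

**Phases.** Apply (G3) to a prolongation of $\gamma_j$ and multiply the arrival time by a constant. This gives a real solution of $g(\nabla\phi_j,\nabla\phi_j)=0$ near $\gamma_j$ with $n_j\nabla\phi_j(x)=\xi_j$. By (5), $x$ is a critical point of
$$\Psi=\sum_j n_j\phi_j.$$

We can make this critical point nondegenerate. Take a spacelike hypersurface through $x$, with coordinates $y$ centred at $x$. Add $\epsilon|y|^2$ to the restriction of each $\phi_j$ and solve the eikonal equation again. For small $\epsilon$ the solution still exists near $\gamma_j$. The Hessian of an eikonal solution annihilates its gradient. Hence the Hessian at $x$ changes by $\epsilon B_j$, where $B_j\ge0$ has kernel $\mathbb R\xi_j$. Since $\sum n_jB_j$ is positive definite, $\operatorname{Hess}\Psi(x)$ is nondegenerate for small $\epsilon>0$.

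**Amplitudes.** We have
$$P(e^{i\lambda\phi_j}a)=e^{i\lambda\phi_j}(-i\lambda\mathcal T_ja+Pa),\qquad \mathcal T_j=2\nabla\phi_j-\Box_g\phi_j-X\phi_j .$$
Choose a small hypersurface $\Sigma_j\subset W$ transversal to $\gamma_j$ at $z_j$. Choose a real $b_j\in C_c^\infty(\Sigma_j)$ with small support and $b_j(z_j)>0$. Solve
$$\mathcal T_ja_{j,0}=0,\quad a_{j,0}|_{\Sigma_j}=b_j;\qquad \mathcal T_ja_{j,l+1}=Pa_{j,l},\quad a_{j,l+1}|_{\Sigma_j}=0. \tag{6}$$
For $j=0$, use $P^t=\Box_g-X+V-\operatorname{div}X$ in place of $P$ throughout.

Put $d'=d/2$ if $m\ge3$, and $d'=d/2+2$ if $m=2$.

**Lemma 4.** *There are numbers $c_0,c_1,\dots$ such that, for every $L$, there are sources $f_j=f_j(\lambda)\in C_c^\infty(W)$ with $\|f_j\|_{C^s}\le C_L\lambda^{s+1}$ and*
$$\lambda^{d'}Q=e^{i\lambda\Psi(x)}\sum_{l=0}^Lc_l(i\lambda)^{-l}+O(\lambda^{-L-1}),\qquad\lambda\ge1. \tag{7}$$
*The leading coefficient is*
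$$c_0=c_\Psi\,H\prod_j a_{j,0}(x)^{n_j}\ne0. \tag{8}$$
*Here $c_\Psi\ne0$ depends only on $g(x)$ and $\operatorname{Hess}\Psi(x)$. If $m\ge3$, then $H=h(x)$. If $m=2$, then*
$$H=h(x)^2\sum_{1\le j<l\le3}g(\xi_j+\xi_l,\xi_j+\xi_l)^{-1}.$$

*Proof.* Prolong $\gamma_j$ slightly at both ends, keeping it regular. Let $\chi_j$ be a cutoff in the flow parameter of $\nabla\phi_j$ that equals $1$ near $\gamma_j$ and falls to zero within these prolongations. For $L'$ large, put
$$w_j=\chi_je^{i\lambda\phi_j}\sum_{l\le L'}(i\lambda)^{-l}a_{j,l}.$$
Then $Pw_j=f_j+f_j'+r_j$. Here $r_j=O(\lambda^{k-L'})$ in $C^k$, while $f_j$ and $f_j'$ are the commutator terms beyond $z_j$ and beyond $x$, respectively. The source $f_j$ is supported in $W$ near $z_j$ and satisfies the stated bound.

Let $j\ge1$. By (G2), no causal curve runs from the part of the prolonged $\gamma_j$ after $x$ to the prolonged $\gamma_0$ near $z_0$. Thus, if the supports are small, $Gf_j'$ vanishes on $J^-(\operatorname{supp}f_0)$. In the same way, $G^tf_0'$ vanishes on $\operatorname{supp}w_j$. In $Q$ we may therefore replace $v_1,v_2,v_3$ by $w_1,w_2,w_3$, and then $v_0$ by $w_0$. By energy estimates, the error is $O(\lambda^{-d'-L-1})$ for $L'$ large.

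By (G2), any two of the prolonged segments meet only at $x$. So products of two different $w_j$ are supported near $x$. For $m\ge3$, stationary phase [H, §7.7] now gives (7) and (8).

For $m=2$, the vector $\nabla(\phi_j+\phi_l)$ is not null near $x$, because a sum of two nonparallel null vectors is not null. An algebraic recursion therefore solves $Pw=hw_jw_l$ to any order, with
$$w=\lambda^{-2}e^{i\lambda(\phi_j+\phi_l)}\big(e_0+(i\lambda)^{-1}e_1+\cdots\big),\qquad e_0=\frac{h\,a_{j,0}a_{l,0}}{g(\nabla\phi_j+\nabla\phi_l,\nabla\phi_j+\nabla\phi_l)} .$$
This $w$ has compact support, so it equals $G(hw_jw_l)$ to any order. Stationary phase again gives (7) and the formula for $c_0$.

The three denominators $s_1,s_2,s_3$ in $H$ have sum $g(\xi_0,\xi_0)=0$. Hence
$$\frac1{s_1}+\frac1{s_2}+\frac1{s_3}=-\frac{s_1^2+s_2^2+s_3^2}{2s_1s_2s_3}\ne0.\qquad\blacksquare$$

**Uniformity.** Lemma 4 holds uniformly for systems and eikonal solutions that converge in $C^\infty$ to the given ones, with fixed $\Sigma_j,b_j,\chi_j$. The point $x$ is then replaced by the nearby critical point of the perturbed $\Psi$. The causal separations in the proof persist by (G4).

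## 5. The limit spacetimes are conformal

This section uses only that $Q=\tilde Q$ and that $S=\tilde S$ on $U'$. Its statements are symmetric in the two systems.

**Lemma 5.** *If $\omega_1,\omega_2$ are incoming and $\omega_0$ is outgoing at $x\in D$, then $\tilde\gamma^+(\omega_1)$, $\tilde\gamma^+(\omega_2)$ and $\tilde\gamma^-(\omega_0)$ have a common point.*

*Proof.* Common points lie in the compact closure of $\tilde D$, so the conclusion is a closed condition on the rays. We may thus assume that the rays are regular and belong to a configuration. By (G5), we may also assume that $\omega_1,\omega_2,\omega_3$ lie on different $\tilde g$-geodesics.

Suppose that there is no common point, and take the sources of Lemma 4. Let $\Gamma_j\subset T^*\tilde M\setminus0$ be the $\tilde g$-geodesic flowout of
$$\{(z,t\,d\phi_j(z)):z\in\operatorname{supp}f_j,\ t>0\},$$
taken to the future for $j\ge1$ and to the past for $j=0$. Let $N_j$ be its projection to $\tilde M$. Only the parts over $\tilde D$ matter. For small supports and short prolongations, $N_0\cap N_1\cap N_2=\emptyset$. Moreover, covectors over the same point from two of $\Gamma_1,\Gamma_2,\Gamma_3$ are never parallel.

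Say that a family $u_\lambda$ is *carried by* a closed cone $\Gamma$ if each of its local $C^k$ norms is polynomially bounded in $\lambda$, and $\lambda^Nu_\lambda\to0$ in Hörmander's space $\mathcal D'_\Gamma$ for every $N$. Such a family is $O(\lambda^{-\infty})$ away from the projection of $\Gamma$.

By nonstationary phase, $f_j$ is carried by the cone displayed above. The wave front relation of $\tilde G$ lies in the union of the diagonal and the forward null bicharacteristic relation [DH, §6.5]. By the continuity of the operations in [H, §8.2], $\tilde v_j$ is carried by $\Gamma_j$. For $m\ge3$, it follows that $\tilde Q=O(\lambda^{-\infty})$.

For $m=2$, let $1\le j<l\le3$. The fibrewise sum $\Gamma_j+\Gamma_l$ over $N_j\cap N_l$ contains neither zero nor a null covector. The product $\tilde v_j\tilde v_l$ is carried by this sum. Indeed, it is $O(\lambda^{-\infty})$ in $\mathcal D'$ by the product theorem. Write its localized Fourier transform as a convolution. At a frequency outside a conic neighbourhood of $\Gamma_j+\Gamma_l$, one of the two factors is always $O(\lambda^{-\infty})$. Rapid decay in the frequency then follows from the polynomial $C^k$ bounds.

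Since this cone is noncharacteristic, it also carries $\tilde G(\tilde h\tilde v_j\tilde v_l)$. Hence $\tilde Q=O(\lambda^{-\infty})$ for $m=2$ as well. This contradicts $Q=\tilde Q$ and Lemma 4. ∎

**Proposition 6.** *There is a conformal diffeomorphism $\Phi_0:D\to\tilde D$ that is the identity on $W$. The points $x$ and $\Phi_0(x)$ have the same regular incoming and outgoing rays.*

*Proof.* For $x\in D$ and $y\in\tilde D$, write $x\sim y$ if $t_a^\pm(x)=\tilde t_a^\pm(y)$ for all $a$ and both signs.

*Step 1: the numbers $t_a^+(x)$ determine the regular outgoing rays of $x$.* They determine the set $W\cap(J^+(x)\setminus I^+(x))$. A ray is regular outgoing exactly when a short two-sided arc of its geodesic lies in this set. For the nontrivial implication, join $x$ causally to the start of the arc and continue along the arc. The resulting curve must be an optimal null segment.

The same holds for $t_a^-$ and incoming rays. By (G2), distinct points of one spacetime cannot have the same regular outgoing rays. So each point is related by $\sim$ to at most one point.

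*Step 2: suppose that $\omega_1,\omega_2$ are regular incoming at both $x$ and $y$, with distinct directions at both points. Then $x\sim y$.*

By (G2), $y$ is the first common point of $\tilde\gamma^+(\omega_1)$ and $\tilde\gamma^+(\omega_2)$. Apply Lemma 5 with an outgoing ray of $x$ based at $\mu_a(t_a^+(x))$. This gives $y\le\mu_a(t_a^+(x))$, that is, $\tilde t_a^+(y)\le t_a^+(x)$. By symmetry equality holds. Thus $x$ and $y$ have the same regular outgoing rays.

Now take an incoming ray $\eta_1$ of $x$ based at $\mu_a(t_a^-(x))$. By (G5), there is an incoming ray $\eta_2$ of $x$ on a different $\tilde g$-geodesic. The set $\tilde\gamma^+(\eta_1)\cap\tilde\gamma^+(\eta_2)$ is countable. By Lemma 5, it meets $\tilde\gamma^-(\omega_0)$ for every regular outgoing ray $\omega_0$ of $y$.

There are uncountably many directions of such rays at $y$. Hence two of them, with distinct directions, pass through the same point $y'$ of this set. By (G2), $y'$ does not come after $y$. Therefore $\mu_a(t_a^-(x))\le y'\le y$, and so $t_a^-(x)\le\tilde t_a^-(y)$. Symmetry gives equality.

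*Step 3: every $x\in D$ is related to some $y$.* Step 2 with short rays shows that $x\sim x$ for $x\in W$. The set of $x$ related to some $y$ is closed in $D$, because the functions $t_a^\pm,\tilde t_a^\pm$ are continuous and
$$y\in J^+_{\tilde g}(\mu(t_0^-(x)))\cap J^-_{\tilde g}(\mu(t_0^+(x))).$$

To see that this set is open, let $x\sim y$. Choose common regular rays $\omega_0$ (outgoing) and $\omega_1,\omega_2$ (incoming), with distinct directions at both points. By (G2), their three half-geodesics in $\tilde M$ have only $y$ in common. For $x'$ near $x$, choose nearby regular rays of $x'$. Lemma 5 gives a common point $y'$ in $\tilde M$, and $y'\to y$ as $x'\to x$. By (G1) and Step 2, $x'\sim y'$.

Since $D$ is connected, $\sim$ defines a continuous map $\Phi_0$ on $D$. By symmetry it is a homeomorphism onto $\tilde D$.

*Step 4: smoothness.* Let $x\sim y$. If a common regular outgoing ray is based on $\mu_a$, then $t_a^+$ and $\tilde t_a^+$ are smooth near $x$ and $y$ by (G3), and $t_a^+=\tilde t_a^+\circ\Phi_0$. The covectors $d\tilde t_a^+(y)$ so obtained fill an open set of null directions. Thus $d$ of these functions are coordinates at $y$, and $\Phi_0$ is smooth. By symmetry its inverse is smooth.

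The pullback by $\Phi_0$ takes an open piece of the null cone into the null cone. For $d\ge3$, such a piece determines a Lorentzian quadratic form up to a factor. Hence $\Phi_0$ is conformal. ∎

From now on we identify $\tilde D$ with $D$ by $\Phi_0$.

## 6. Comparing the expansions

**Lemma 7.** *Let $\sigma_\nu,\tilde\sigma_\nu$ be real. For each $l$, let $c_{l,\nu}$ and $\tilde c_{l,\nu}$ be bounded in $\nu$, with $|c_{0,\nu}|$ bounded away from zero. Suppose that there is $N$ such that, for every $L$ and all $\lambda\ge1$,*
$$\Big|e^{i\lambda\sigma_\nu}\sum_{l\le L}c_{l,\nu}(i\lambda)^{-l}-e^{i\lambda\tilde\sigma_\nu}\sum_{l\le L}\tilde c_{l,\nu}(i\lambda)^{-l}\Big|\le C_L(\epsilon_\nu\lambda^N+\lambda^{-L-1}).$$
*Then $c_{l,\nu}\approx\tilde c_{l,\nu}$ for every $l$.*

*Proof.* Fix $L$ and omit the index $\nu$. Put
$$\Lambda=\epsilon^{-1/(N+L+1)},\qquad \kappa=\Lambda(\sigma-\tilde\sigma),\qquad p(t)=\sum_{l\le L}c_l(i\Lambda)^{-l}t^{L-l},$$
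and define $\tilde p$ likewise. Taking $\lambda=\Lambda t$ gives
$$e^{i\kappa t}p(t)-\tilde p(t)=O(\Lambda^{-L-1}),\qquad1\le t\le2. \tag{9}$$
In particular, $c_0e^{i\kappa t}-\tilde c_0=O(\Lambda^{-1})$ on the whole interval. This forces $\kappa\to0$.

Insert $e^{i\kappa t}=1+i\kappa t+O(\kappa^2)$ into (9), and take the finite difference of order $L+1$ with step $1/(L+1)$. It annihilates $p$ and $\tilde p$, and sends $tp(t)$ to a fixed nonzero multiple of $c_0$. Hence $|\kappa|\le C(\Lambda^{-L-1}+\kappa^2)$, and so $\kappa=O(\Lambda^{-L-1})$.

Now (9) gives $p-\tilde p=O(\Lambda^{-L-1})$ on $[1,2]$. Comparing coefficients,
$$|c_l-\tilde c_l|\le C\Lambda^{l-L-1}=C\epsilon^{(L+1-l)/(N+L+1)}.$$
The exponent tends to $1$ as $L\to\infty$, and $\epsilon_\nu\approx0$. ∎

Let $x_\nu\to x\in D$. A *moving ray* through $x_\nu$ is a sequence of $g_\nu$-null segments joining $x_\nu$ to base points in $W$ and converging to the segment of a regular ray of $x$. Its *companion* is the sequence of $\tilde g_\nu$-geodesic segments with the same initial data at the base points, continued slightly past $x$. The companions converge to a prolongation of the same limit segment, because $g$ and $\tilde g$ are conformal.

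A *moving configuration* consists of four moving rays whose directions at $x_\nu$ lie on a circle and whose limits form a configuration.

Given a moving configuration, choose $\phi_j,\Sigma_j,b_j,\chi_j$ for its limit as in Section 4. By the method of characteristics there are $g_\nu$-eikonal solutions $\phi_{j,\nu}\to\phi_j$ whose gradients at $x_\nu$ are tangent to the moving rays and satisfy $\sum n_j\nabla\phi_{j,\nu}(x_\nu)=0$.

Let $\tilde\phi_{j,\nu}$ be the $\tilde g_\nu$-eikonal solution that agrees with $\phi_{j,\nu}$ near $z_j$. The eikonal equation is conformally invariant. So $\tilde\phi_{j,\nu}$ exists on a fixed neighbourhood of $\gamma_j$ and also converges to $\phi_j$. Consequently $\sum n_j\tilde\phi_{j,\nu}$ has a unique critical point $y_\nu$ near $x$, and $y_\nu\to x$.

Since $S_\nu=\tilde S_\nu$ on $W$, Lemma 4 produces the same sources for both systems. By (4) and (7), Lemma 7 applies with $N=d'+(s+1)\sum n_j$, which does not depend on $L$. We obtain
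$$c_{l,\nu}\approx\tilde c_{l,\nu}\qquad\text{for all }l. \tag{10}$$

## 7. The metric

Say that a sequence $y_\nu\to x$ *matches* a moving ray if its distance from the companion is $\approx0$.

**Lemma 8.** *For every $x_\nu\to x\in D$ there is a sequence $y_\nu\to x$, unique up to $\approx$, that matches all moving rays through $x_\nu$.*

*Proof.* Two companions with distinct limit directions make an angle bounded away from zero near $x$. A sequence matching both is therefore unique up to $\approx$.

Take a moving configuration, and let $y_\nu$ be the critical point from Section 6. Let $\pi_\nu$ and $\tilde\pi_\nu$ be the projections onto $\Sigma_j$ along the characteristics of $\phi_{j,\nu}$ and $\tilde\phi_{j,\nu}$. Replace $b_j$ by $b_je^\psi$, where $\psi$ is a coordinate function on $\Sigma_j$. By (6) and (8), this multiplies $c_{0,\nu}$ and $\tilde c_{0,\nu}$ by
$$e^{n_j\psi(\pi_\nu x_\nu)}\qquad\text{and}\qquad e^{n_j\psi(\tilde\pi_\nu y_\nu)},$$
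respectively. Both choices of amplitude satisfy (10). Hence $\pi_\nu x_\nu\approx\tilde\pi_\nu y_\nu$. The characteristic of $\tilde\phi_{j,\nu}$ through $\pi_\nu x_\nu$ is the companion of the $j$-th ray. So $y_\nu$ matches all four rays.

Now consider triples of moving rays, two incoming and one outgoing, with distinct limit directions. Each triple extends to a moving configuration, so some sequence matches all three rays. By uniqueness, any sequence matching two of them also matches the third.

Start with one triple and its sequence $y_\nu$. Given any moving ray, replace the members of the triple one at a time until all three limit directions differ from that of the given ray. Then substitute the given ray for a member of the same kind. The sequence $y_\nu$ matches every ray used in this process. ∎

A *phase pair at $x$* consists of eikonal solutions $\phi_\nu,\tilde\phi_\nu$ near the segment of a regular ray of $x$, as in Section 6. They agree near the base point and have a common limit whose gradient is nonzero and tangent to the segment. Every regular ray has a phase pair.

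If $x_\nu$ converges to a point near $x$, the characteristics of $\phi_\nu$ through $x_\nu$ form a moving ray. Phases are constant along characteristics. So the sequence of Lemma 8 satisfies
$$\tilde\phi_\nu(y_\nu)\approx\phi_\nu(x_\nu). \tag{11}$$

Choose $d$ phase pairs whose limit differentials at $x$ are independent. Near $x$, define
$$\Phi_\nu^{\rm loc}=(\tilde\phi_\nu^1,\dots,\tilde\phi_\nu^d)^{-1}\circ(\phi_\nu^1,\dots,\phi_\nu^d).$$
Then $\Phi_\nu^{\rm loc}\to\mathrm{id}$ in $C^\infty$, and $\Phi_\nu^{\rm loc}(x_\nu)\approx y_\nu$ by (11). By Lemma 8, (II) and (I), any two such local maps are $\approx$ on their common domain.

Embed $D$ in a Euclidean space, average the local maps with a locally finite partition of unity, and project back to $D$ through a tubular neighbourhood. This gives maps $\Phi_\nu\to\mathrm{id}$ in $C^\infty_{\rm loc}(D)$ that are $\approx$ to each local map. Short rays inside $W$ lie on their own companions, so $\Phi_\nu\approx\mathrm{id}$ on $W$.

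For every phase pair at $x$, (11) gives $\tilde\phi_\nu\circ\Phi_\nu\approx\phi_\nu$ near $x$. By (I) we may differentiate this relation. The eikonal equation for $\tilde\phi_\nu$ then yields
$$(\Phi_\nu^*\tilde g_\nu)^{-1}(d\phi_\nu,d\phi_\nu)\approx0.$$

Choose $d(d+1)/2-1$ phase pairs such that the only quadratic forms vanishing on all their limit differentials at $x$ are multiples of $g^{-1}$. This is possible because the available null directions form an open set. The corresponding linear conditions remain uniformly independent near $x$ for large $\nu$, and $g_\nu^{-1}$ satisfies them exactly. Hence, on $D$,
$$(\Phi_\nu^*\tilde g_\nu)^{-1}\approx\rho_\nu\,g_\nu^{-1},\qquad \rho_\nu:=\tfrac1d\operatorname{tr}\big((\Phi_\nu^*\tilde g_\nu)^{-1}g_\nu\big). \tag{12}$$
The functions $\rho_\nu$ converge in $C^\infty_{\rm loc}$ to a positive function, and $\rho_\nu\approx1$ on $W$.

## 8. The lower order terms

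The ratio $h/\tilde h$ is positive on the connected set $D$, since it never vanishes and equals $1$ on $W$. Define positive functions by
$$\beta_\nu^{m-1}=\rho_\nu h_\nu/\Phi_\nu^*\tilde h_\nu,\qquad\alpha_\nu=\rho_\nu\beta_\nu.$$
They converge in $C^\infty_{\rm loc}$ to positive functions and are $\approx1$ on $W$. By (12),
$$\alpha_\nu^{-1}\beta_\nu^m\Phi_\nu^*\tilde h_\nu=h_\nu,\qquad \alpha_\nu^{-1}(\Phi_\nu^*\tilde P_\nu)\beta_\nu\approx P_\nu+Y_\nu+q_\nu. \tag{13}$$
Here the real vector fields $Y_\nu$ and functions $q_\nu$ are bounded in $C^\infty_{\rm loc}(D)$ and are $\approx0$ on $W$. We must show that they are $\approx0$ on $D$.

The numbers $c_l$ are computed from the coefficients near the four segments and the initial data on the $\Sigma_j$. The computation consists of solving ordinary differential equations, locating a nondegenerate critical point, and finitely many algebraic operations and differentiations. Changing the inputs by $\approx0$ therefore changes $c_l$ by $\approx0$.

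The $c_l$ are also gauge invariant. Under $(\Phi,\alpha,\beta)$ the formal waves transform by
$$w_j\mapsto\beta^{-1}\Phi^*w_j\quad(j\ge1),\qquad w_0\,dV\mapsto\alpha\,\Phi^*(w_0\,dV),$$
and this preserves the integral defining $Q$. Our gauge changes the initial data only by $\approx0$. Thus (10) holds with $\tilde c_{l,\nu}$ computed from $(P_\nu+Y_\nu+q_\nu,h_\nu)$. The two expansions now have the same phases and the same critical point $x_\nu$.

### The vector field

For a moving ray $\omega$, let $F(\omega)=\frac12\int Y_\nu^\flat$, integrated along the ray from its base point to $x_\nu$. By (6), adding $Y_\nu$ multiplies $a_{j,0}(x_\nu)$ by $e^{F(\omega_j)}$ for $j\ge1$, and by $e^{-F(\omega_0)}$ for $j=0$. Here sliding a base point onto $\Sigma_j$ changes $F$ only by $\approx0$. By (8) and (10),
$$F(\omega_0)\approx F(\omega_1)+F(\omega_2)+n_3F(\omega_3) \tag{14}$$
for every moving configuration.

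Let $\omega_1,\omega_1'$ be incoming moving rays with distinct limit directions. Choose an outgoing $\omega_0$ with a third limit direction. Choose $\omega_2,\omega_3$ on the circle through these three directions, close to $\omega_1$. Comparing the two instances of (14) gives $F(\omega_1)\approx F(\omega_1')$. The same argument applies to two outgoing rays, using a circle through them and an incoming direction. Rays with equal limit directions are compared through a third ray. So, up to $\approx$, $F$ has one value on all incoming rays through $x_\nu$ and one value on all outgoing rays.

Fix $x$ and take $d$ incoming phases $\phi_\nu^l$ with independent limit gradients at $x$. Integration along their characteristics gives smooth functions $F_\nu^l$ near $x$ with
$$dF_\nu^l(\nabla\phi_\nu^l)=\tfrac12Y_\nu^\flat(\nabla\phi_\nu^l).$$
By (II) and (I), all of them are $\approx F_\nu^{\rm in}:=F_\nu^1$. Hence $dF_\nu^{\rm in}\approx\frac12Y_\nu^\flat$. Outgoing phases similarly give $dF_\nu^{\rm out}\approx\frac12Y_\nu^\flat$.

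But (14) says that $F_\nu^{\rm out}\approx(2+n_3)F_\nu^{\rm in}$. Differentiating, we conclude that $Y_\nu\approx0$.

### The potential

We may now drop $Y_\nu$. Adding $q_\nu$ leaves $a_{j,0}$ unchanged and adds $a_{j,0}R_j$ to $a_{j,1}$, where
$$2\nabla\phi_{j,\nu}(R_j)=q_\nu,\qquad R_j|_{\Sigma_j}=0. \tag{15}$$
It follows that
$$\tilde c_{1,\nu}-c_{1,\nu}=c_{0,\nu}\sum_jn_jR_j(x_\nu).$$
This also holds for $m=2$, because the potential enters the recursion for $e_0,e_1,\dots$ directly only from $e_2$ onwards.

Fix an outgoing moving ray. Choose convergent parametrized circles $Z_\nu(\tau)$ at $x_\nu$ that contain its direction at a fixed parameter $r_1$, and whose limit contains a regular incoming direction. Choose two more outgoing moving rays, with parameters $r_2,r_3$. For each $j=1,2,3$, choose two incoming moving rays, giving two possible values of $\tau_j$. We take all nine parameters distinct and independent of $\nu$.

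For each of these rays, let $\mathcal I(\tau)$ be the oriented integral of $q_\nu$ from the base point to $x_\nu$, in the affine parameter with velocity $Z_\nu(\tau)$ at $x_\nu$. By (5) and (15),
$$R_j(x_\nu)\approx\frac{n_j}2\,\mathcal I(\tau_j)\prod_{l\ne j}(\tau_j-\tau_l).$$
So (10) for $c_1$ gives
$$\sum_{j=0}^3n_j^2\,\mathcal I(\tau_j)\prod_{l\ne j}(\tau_j-\tau_l)\approx0,\qquad\tau_0\in\{r_1,r_2,r_3\}.$$

The terms with $j\ge1$ are affine in $\tau_0$. The second divided difference in $\tau_0$ removes them and leaves
$$\sum_{l=1}^3\frac{\Pi(r_l)\,\mathcal I(r_l)}{\prod_{l'\ne l}(r_l-r_{l'})}\approx0,\qquad \Pi(r)=(r-\tau_1)(r-\tau_2)(r-\tau_3).$$
The two choices of each factor span the affine functions. Hence the eight choices of $\Pi$ span all polynomials of degree at most three. By linearity we may take $\Pi(r)=(r-r_2)(r-r_3)$, which gives $\mathcal I(r_1)\approx0$.

Thus the integral of $q_\nu$ along every outgoing moving ray is $\approx0$. For any outgoing phase at any $x\in D$, principles (II) and (I) give $R_0\approx0$ near $x$. By (15), $q_\nu\approx0$.

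## 9. Conclusion of the proofs

**Proof of Theorem 1.** We have proved (13) with $Y_\nu\approx0$ and $q_\nu\approx0$ on $D$. On $W$ we have $\Phi_\nu\approx\mathrm{id}$ and $\alpha_\nu\approx\beta_\nu\approx1$. A cutoff in tubular coordinates makes these equalities exact near $\mu([-1,1])$, at a cost $\approx0$.

The map $\Phi_0$ is conformal and fixes $W$, so it identifies the limit diamonds $K$ and $\tilde K$. Choose an open set $\Omega$ with $K\subset\Omega\Subset D$. Since $\Phi_\nu\to\mathrm{id}$, for large $\nu$ the map $\Phi_\nu$ embeds $\Omega$, and its image contains a fixed neighbourhood of $K$. By (G4), $K_\nu\subset\Omega$ and $\tilde K_\nu\subset\Phi_\nu(\Omega)$ for large $\nu$.

Hence $\Phi_0\circ\Phi_\nu$, $\alpha_\nu$ and $\beta_\nu$ satisfy the conclusion with a constant independent of $\nu$. By Section 2, this proves the theorem. ∎

**Proof of Corollary 2.** We again argue along sequences.

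(a) Computing the first order part of (13) gives
$$Y_\nu\approx\nabla\log\big(\rho_\nu^{(d-2)/2}\beta_\nu^{-2}\big),\qquad\rho_\nu=\beta_\nu^{m-1}.$$
By assumption $(m-1)(d-2)\ne4$, so $d\log\beta_\nu\approx0$. Since $D$ is connected and $\beta_\nu\approx1$ on $W$, we get $\alpha_\nu\approx\beta_\nu\approx1$ on $D$.

(b) In this case the construction gives $\Phi_0=\Phi_\nu=\mathrm{id}$, $\rho_\nu=1$ and $Y_\nu\approx-2\nabla\log\beta_\nu$. Again $\alpha_\nu\approx\beta_\nu\approx1$. ∎

**Proof of Proposition 3.** Take a straight observer in Minkowski space, a thin neighbourhood $U$, and an interior point $x_0$ of $K$ outside $\overline U$. Let $\chi\in C_c^\infty(\mathbb R^d)$ with $\chi(0)=1$, and put
$$V_r(x)=e^{-1/r}\chi((x-x_0)/r),\qquad V_0=0.$$
The systems $S_r=(\Box+V_r,1)$, for $r$ in a small interval $[0,r_0]$, form an a priori class. Their small solutions are uniformly bounded. By the energy estimate, the pair $S_r,S_0$ satisfies (2) with
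$$\delta=C\|V_r\|_{L^2}=C'e^{-1/r}r^{d/2}.$$

Consider
$$E(P)=V-\tfrac12\operatorname{div}X+\tfrac14g(X,X)-\tfrac{d-2}{4(d-1)}\operatorname{Scal}_g.$$
This is a smooth function of the 2-jet of the coefficients of $P$. It is unchanged by conjugation with a positive function. Together with the covariance of the conformal wave operator, this gives $E(\alpha^{-1}P\beta)=(\beta/\alpha)E(P)$.

So $E$ vanishes for every gauge transform of the flat operator $\Box$, whereas $E(\Box+V_r)(x_0)=e^{-1/r}$. Estimate (3) with $\theta=1$ and $k=2$ would therefore imply $e^{-1/r}\le Ce^{-1/r}r^{d/2}$. This is false as $r\to0$. ∎
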